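# Smoothness of the density of states of the two-dimensional Anderson model at every disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the integrated density of states of the Anderson model on $\mathbb Z^2$ is infinitely differentiable at all energies and at every positive disorder. The single-site law may be any compactly supported law whose density is continuous almost everywhere. The uniform law is included, which answers a 1984 question of Simon in dimension two. For a Gaussian potential of any positive variance, the density of states extends holomorphically to a strip. The proof expands the return amplitude over coarse trajectories. Frequency-weighted integrals of the periodogram of a trajectory identify a time scale on which it is nearly straight. On that scale the trajectory stays in thin tubes, and averaging over the potential in these tubes produces enough decay to offset their number. No localization estimate is used.

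## 1. Introduction

Operators with random coefficients are the standard description of waves in disordered media. Their most basic statistic is the limiting eigenvalue distribution, known as the integrated density of states (IDS). For Wigner and sample covariance matrices, the Stieltjes transform of the limit solves a closed equation from which its regularity can be deduced. Lattice operators have no such equation in general, and the regularity of their IDS is much less understood.

The central example is the Anderson model $H_V=\Delta+V$ on $\ell^2(\mathbb Z^d)$, given by
$$
(H_Vu)(x)=\sum_{y\sim x}u(y)+V_xu(x),\qquad x\in\mathbb Z^d. \tag{1.1}
$$
The sum runs over nearest neighbors and the $V_x$ are iid, classically uniform on $[-\lambda,\lambda]$. For $\lambda=0$ the IDS has van Hove singularities, and any positive disorder is expected to remove them. Simon (1984, Problem 12C) asked whether the IDS is $C^\infty$ at all couplings.

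In every dimension, the IDS is log-Hölder continuous (Craig and Simon, 1983), and it is Lipschitz when the single-site density is bounded (Wegner, 1981). Higher regularity is known in three situations. The first is one-dimensional geometry, where transfer matrices are available (Simon and Taylor, 1985; Campanino and Klein, 1986; Klein and Speis, 1988). The second is large disorder or extreme energy (Edwards and Thouless, 1971; Constantinescu, Fröhlich and Spencer, 1984; Bovier et al., 1988). Dolai, Krishna and Mallick (2020) extended this to the regime of exponential fractional-moment localization, for smooth single-site densities. The third is the exactly solvable Cauchy law (Lloyd, 1969). In the plane, Disertori and Lager (2017) treated the related model of Gaussian band matrices with large band width. For (1.1) with $d=2$ and a weak uniform or Gaussian potential, we know of no earlier proof that the IDS is even $C^1$ throughout the spectrum.

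Here we settle the case $d=2$. The task is to prove rapid decay of the Fourier transform of the density of states, which is an averaged return amplitude. Translating the potential by $-i\eta$ on a set $\mathcal T$ costs a factor $\exp(C\eta^2|\mathcal T|)$. It damps a particle that spends time $s$ in $\mathcal T$ by $e^{-\eta s}$. The best choice of $\eta$ leaves
$$
\exp(-cs^2/|\mathcal T|). \tag{1.2}
$$
In the plane, the region accessible in time $s$ has area of order $s^2$, so (1.2) gives no decay. A tube of length $s$ and width $s/M$, however, gives $e^{-cM}$, and only $O(M^2)$ such tubes start at a given point. What is needed is a reason for the particle to move in straight lines.

We obtain one from a device resembling that on which Namdari, Aue and Paul (2025) base their estimator for high-dimensional linear processes. They integrate the periodogram against several weight functions, each concentrated on its own frequency band. We form similar integrals for the increments of a trajectory. The increments have bounded total power, so some band carries almost none of it. Lower frequencies then describe a slowly turning curve, and higher frequencies describe small displacements from that curve.

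Several other ingredients have known antecedents. The selection of a scale is a frequency-domain form of coarse differentiation, as in Eskin, Fisher and Whyte (2012). Complex translations in two dimensions go back to McBryan and Spencer (1977). Coarse graining combined with a change of the disorder along a tube is used for directed polymers by Lacoin (2010). For compactly supported laws we also use the site-by-site unique continuation of Craig and Simon (1983), and the passage from resolvent estimates to observability of Burq and Zworski (2004).

The paper makes three contributions.

- We prove that the IDS on $\mathbb Z^2$ is $C^\infty$ for every compactly supported, almost everywhere continuous single-site density.
- We prove that it is real analytic for every nondegenerate Gaussian potential.
- We give a decomposition of the return amplitude that reduces both statements to an estimate on thin tubes.

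Section 2 states the results. Section 3 selects the time scale, and Section 4 constructs the decomposition. Section 5 gives a criterion for decay and applies it to the two classes of potentials. Section 6 discusses what remains open. All proofs are in the Appendix.

## 2. Regularity of the limiting spectral distribution

From now on $d=2$. We write $|x|$ for the maximum norm on $\mathbb R^2$, which is also used for distances between sets, and $|x|_2$ for the Euclidean norm. The IDS is the distribution function
$$
F(E)=\mathbb E\langle\delta_0,\mathbf 1_{(-\infty,E]}(H_V)\delta_0\rangle .
$$
It is the almost sure limit of the empirical spectral distributions of $H_V$ restricted to growing boxes. Its Fourier transform is
$$
\gamma(t)=\int e^{-itE}\,dF(E)=\mathbb E\langle\delta_0,e^{-itH_V}\delta_0\rangle .
$$
We impose **A.1** together with one of **A.2** and **A.3**.

- **A.1** The variables $(V_x\colon x\in\mathbb Z^2)$ are real and iid with law $\mu$.
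- **A.2** The law $\mu$ has a density that vanishes outside an interval $[-\lambda,\lambda]$ and is continuous at Lebesgue almost every point.
- **A.3** The law $\mu$ is Gaussian with variance $\sigma^2>0$.

Neither alternative restricts the strength of the disorder. The density in **A.2** may have jumps and may be unbounded.

**Theorem 2.1.** *Under **A.1** and **A.2**, for every $m\in\mathbb N$ there is $C_m<\infty$ such that*
$$
|\gamma(t)|\le C_m(1+|t|)^{-m},\qquad t\in\mathbb R .
$$
*Consequently $F\in C^\infty(\mathbb R)$. In particular, this holds for the uniform law on $[-\lambda,\lambda]$, for every $\lambda>0$.*

**Theorem 2.2.** *Under **A.1** and **A.3**, there are $c,C>0$, depending only on $\sigma$, such that $|\gamma(t)|\le Ce^{-c|t|}$ for all $t\in\mathbb R$. Consequently $F$ has a density that extends holomorphically to $\{|\Im E|<c\}$.*

Under **A.2** the spectrum is compact, so $F$ cannot be analytic on all of $\mathbb R$. In both theorems the statement about $F$ follows from the bound on $\gamma$ by Fourier inversion. Since $|\gamma|\le1$ and $\gamma(-t)=\overline{\gamma(t)}$, only large positive $t$ need be considered.

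## 3. Weighted integrals of the periodogram of a trajectory

Fix integers $M\ge2$ and $N\ge1$, and put
$$
J=2\cdot10^5M^2,\qquad n=NM^{J+1},\qquad N_j=NM^{J-j}\quad(0\le j\le J). \tag{3.1}
$$
A *trajectory* is a sequence $y=(y_0,\dots,y_n)$ in $\mathbb Z^2$ with $y_0=y_n=0$. Its $k$th step is *long* if $|y_k-y_{k-1}|>13$. Its *skeleton at level $j$* is
$$
y^{(j)}_k=\lfloor y_{kM^j}/M^j\rfloor,\qquad 0\le k\le MN_j,
$$
with the integer part taken coordinatewise.

We divide this skeleton into $N_j$ blocks of $M$ steps, with endpoints $z_b=y^{(j)}_{bM}$. The chord of block $b\in\{0,\dots,N_j-1\}$ consists of the points
$$
c_{b,k}=z_b+\frac kM(z_{b+1}-z_b),\qquad 0\le k\le M .
$$
The block is *flat* if
$$
|z_{b+1}-z_b|\le108M\qquad\text{and}\qquad |y^{(j)}_{bM+k}-c_{b,k}|\le108\quad(0\le k\le M). \tag{3.2}
$$
Level $j$ is *good* for $y$ if at least half of its blocks are flat.

Good levels can be detected in the frequency domain. Let $\xi_k=y_k-y_{k-1}$ if $1\le k\le n$ and the step is not long, and let $\xi_k=0$ for all other $k\in\mathbb Z$. The periodogram of these increments is
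$$
I(\theta)=\frac1n\Big|\sum_k\xi_ke^{-ik\theta}\Big|_2^2,\qquad |\theta|\le\pi .
$$
Let $\psi_L(\theta)=L^{-1}\sum_{l=0}^{L-1}e^{-il\theta}$ be the transfer function of a moving average of length $L$, and define
$$
g_j=|\psi_{M^j}-\psi_{M^{j+2}}|^2,\qquad S_j=\frac1{2\pi}\int_{-\pi}^{\pi}g_j(\theta)I(\theta)\,d\theta . \tag{3.3}
$$
The weight $g_j$ is concentrated on frequencies between $M^{-j-2}$ and $M^{-j}$.

**Proposition 3.1.** *Every trajectory has a level $j\in\{0,\dots,J\}$ with $S_j\le1/(4M^2)$. If the trajectory has at most $N/4$ long steps, then any such level is good.*

The level depends on the trajectory, but the number of candidate levels does not depend on $N$.

## 4. Decomposition of the return amplitude

Amplitudes of trajectories are complex numbers, so a sum over some of the trajectories can be far larger than the sum over all of them. We therefore group trajectories so that each group is represented by a product of operators of controlled norm.

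Call a complex potential $V$ *dissipative* if $\Im V$ is bounded and nonpositive. Fix a real number $\tau\ge1$, and put $t=n\tau$ and $\tau_j=M^j\tau$. For $a\in\mathbb Z^2$, let $\chi_j(a)$ be the projection onto the cell
$$
Q_j(a)=\mathbb Z^2\cap\tau_j\big(a+[0,1)^2\big).
$$
Write $U_j=e^{-i\tau_jH_V}$.

**Decomposition procedure:**

1. Assign each trajectory to its largest good level $j$, if it has one.

2. Record the endpoints $z=(z_0,\dots,z_{N_j})$ at that level. They determine every coarser skeleton, because
$$
y^{(j')}_k=\lfloor z_{kM^{j'-j-1}}/M^{j'-j}\rfloor,\qquad j'>j. \tag{4.1}
$$
Let $\mathcal Z_j$ be the set of $z$ with $z_0=z_{N_j}=0$ for which no level $j'>j$ is good.

3. Record the set $\Phi\subset\{0,\dots,N_j-1\}$ of flat blocks. It satisfies $|\Phi|\ge N_j/2$.

4. Let $P_{b,k}=\sum_{|a-c_{b,k}|\le108}\chi_j(a)$. If $|z_{b+1}-z_b|\le108M$, put
$$
Y_b=\chi_j(z_{b+1})\,(U_jP_{b,M-1})\cdots(U_jP_{b,0})\,\chi_j(z_b),
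$$
and otherwise put $Y_b=0$.

5. Set $B_b=Y_b$ for $b\in\Phi$, and $B_b=\chi_j(z_{b+1})U_j^M\chi_j(z_b)-Y_b$ for $b\notin\Phi$. Define
$$
A_{j,z,\Phi}(V)=\langle\delta_0,B_{N_j-1}\cdots B_0\,\delta_0\rangle .
$$

The *tube* $\mathcal T=\mathcal T_{j,z,\Phi}$ is the union of the cells $Q_j(a)$ with $|a-c_{b,k}|\le122$ for some $b\in\Phi$ and $0\le k<M$. A cell has at most $4\tau_j^2$ sites, so
$$
|\mathcal T|\le C_0M\tau_j^2|\Phi|,\qquad C_0=4\cdot245^2. \tag{4.2}
$$
The exponent of $\tau_j$ in (4.2) is where the dimension matters. Finally, put
$$
\Omega(z)=\prod_{b=0}^{N_j-1}\omega(z_{b+1}-z_b),\qquad
\omega(a)=\begin{cases}2,&|a|\le108M,\\ e^{11M+1-|a|},&|a|>108M.\end{cases}
$$

**Proposition 4.1.** *There is an absolute constant $C_1>1$ with the following properties.*

*(a) For every real potential $V$,*
$$
\Big|\langle\delta_0,e^{-itH_V}\delta_0\rangle-\sum_{j=0}^J\sum_{z\in\mathcal Z_j}\sum_{|\Phi|\ge N_j/2}A_{j,z,\Phi}(V)\Big|\le C_1^ne^{-\tau N/4}.
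$$

*(b) Each $A_{j,z,\Phi}$ is entire in each coordinate $V_x$, and $|A_{j,z,\Phi}(V)|\le\Omega(z)$ for dissipative $V$. Moreover, $\sum_{z\in\mathcal Z_j}\Omega(z)\le(C_1M^2)^{N_j}$.*

*(c) If $V$ and $V'$ are dissipative and agree on $\mathcal T_{j,z,\Phi}$, then*
$$
|A_{j,z,\Phi}(V)|\le\Omega(z)\big(\|e^{-i\tau_jH_{V'}}\|+2e^{-2\tau}\big)^{M|\Phi|}.
$$

By (b), summing over the endpoints costs a factor polynomial in $M$ per block. By (c), damping inside the tube gains a factor exponential in $M$ per flat block.

## 5. Decay of the averaged amplitude

### 5.1 Sufficient condition for decay

Given $\kappa>0$, choose $M=M(\kappa)\ge2$ so large that
$$
2C_1M^2e^{-\kappa M/2}\le e^{-1}.
$$
Define $J$ by (3.1), and put $\tau_*=4(1+M^{J+1}\log C_1)$.

**Theorem 5.1.** *Let $V$ be any real random potential and $\mathcal E$ an event. Let $M=M(\kappa)$, $N\ge1$, $\tau\ge\tau_*$ and $t=NM^{J+1}\tau$. Suppose that*
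$$
\big|\mathbb E[\mathbf 1_{\mathcal E}A_{j,z,\Phi}(V)]\big|\le2\,\Omega(z)e^{-\kappa M|\Phi|}\qquad\text{for all }j,z,\Phi. \tag{5.1}
$$
*Then*
$$
\big|\mathbb E\langle\delta_0,e^{-itH_V}\delta_0\rangle\big|\le(2J+3)e^{-N}+\mathbb P(\mathcal E^c).
$$

Any positive $\kappa$ suffices, provided it is obtained independently of $M$. This is why the strength of the disorder plays no role.

### 5.2 Special cases

#### 5.2.1 Gaussian potentials

A Gaussian density is entire, so the potential can be translated by the same imaginary amount at every site of the tube.

**Proposition 5.1.** *Under **A.1** and **A.3**, there is $\tau_\sigma\ge1$, depending only on $\sigma$, such that (5.1) holds with $\kappa=\sigma^2/(8C_0)$ and $\mathcal E$ the whole sample space, for all $M$, $N$ and $\tau\ge\tau_\sigma$.*

#### 5.2.2 Compactly supported potentials

A density satisfying **A.2** cannot be translated into the complex plane. However, all but an arbitrarily small part of its mass lies under a smooth function. For a smooth density, an approximate translation is available.

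**Proposition 5.2.** *Let $q$ be a $C^\infty$ probability density supported in $[-\lambda,\lambda]$, let $C_q=4\lambda\|q''\|_\infty$, and let $h\ge2$ be an integer. There are $\eta_0>0$ and $C<\infty$, depending only on $q$, $\lambda$ and $h$, for which the following holds.*

*Let $X$ be a finite set, let $\eta\in[0,\eta_0]^X$, and let $f\colon\mathbb C^X\to\mathbb C$ be entire in each variable. Suppose that $|f(v)|\le B$ whenever all $\Im v_x\le0$, and that $|f(v-i\eta)|\le B'$ for $v\in[-\lambda,\lambda]^X$. Then*
$$
\Big|\int f(v)\prod_{x\in X}q(v_x)\,dv\Big|\le\Big(B'+CB\sum_{x\in X}\eta_x^{h+1}\Big)\exp\Big(C_q\sum_{x\in X}\eta_x^2\Big).
$$

Only the sites at which the potential is drawn from the smooth part can be translated. We call these sites *active*. A wave might remain in a cluster of inactive sites, so the damping has to be stronger around large clusters.

Let $\mathcal A\subset\mathbb Z^2$ be the set of active sites, and let $R\ge1$ be an integer. Put
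$$
\mathcal N=\{e_1,\,2e_1,\,e_1+e_2,\,e_1-e_2\},\qquad \Lambda=2\lambda+9,\qquad K=25\Lambda^2 .
$$
A *chain of length $r$ from $x$* is a sequence $x=x_1,\dots,x_r$ of inactive sites with increments in $\mathcal N$. Let $r(x)$ be the largest $r\le R$ for which such a chain exists, with $r(x)=0$ for $x\in\mathcal A$. Define
$$
w_y=\sum_{x}\Lambda^{2r(x)}\mathbf 1\{|x-y|\le2r(x)\},\qquad W_y=\mathbf 1_{\mathcal A}(y)\,w_y . \tag{5.2}
$$
Since $4R+1\le5^R$, we have $0\le W_y\le w_y\le K^R$.

**Proposition 5.3.** *Suppose that $r(x)<R$ for all $x$. Let $V$ be real with $\sup_x|V_x|\le\lambda$. If $0<\beta\le1$ and $T\ge12K^{3R/2}$, then*
$$
\big\|\exp\big(-iT(H_V-i\beta T^{-1}W)\big)\big\|\le e^{-3\beta/16}.
$$

Thus $W$ damps as effectively as a constant weight, up to an absolute factor in the exponent. When inactive sites are rare, $W$ also has a bounded second moment, so the cost of the translation is comparable to that in the Gaussian case.

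## 6. Conclusion

We have shown that the IDS of the Anderson model on $\mathbb Z^2$ is smooth at every disorder for a class of laws containing the uniform law, and analytic for Gaussian potentials. The argument combines a quiet frequency band in the periodogram of each trajectory with an average over the potential along thin tubes.

Two questions are left open. First, Simon's question is not settled here for $d\ge3$, where absolutely continuous spectrum at weak disorder has recently been announced (OpenAI, 2026). In those dimensions (4.2) has $\tau_j^d$ in place of $\tau_j^2$, and the gain per block disappears at large scales. Second, our constants deteriorate very quickly as the disorder tends to zero, because the proof passes through $J$ levels. We do not determine the correct width of the strip in Theorem 2.2.

## Appendix A. Proofs

### A.1 Proof of Proposition 3.1

*Existence of a quiet band.* For $0<|\theta|\le\pi$ we have $|1-\psi_L(\theta)|\le L|\theta|$ and $|\psi_L(\theta)|\le\pi/(L|\theta|)$. Hence
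$$
\big|\psi_L(\theta)-\mathbf 1\{L|\theta|\le1\}\big|\le\pi\min\{L|\theta|,(L|\theta|)^{-1}\}.
$$
Along $L=M^j$, the squares of the minimum sum to at most $8/3$. The indicators for $M^j$ and $M^{j+2}$ differ for at most two values of $j$. The triangle inequality in $\ell^2$ gives
$$
\sum_{j\ge0}g_j(\theta)\le\big(2\pi\sqrt{8/3}+\sqrt2\big)^2<140 .
$$
By Parseval's identity,
$$
\frac1{2\pi}\int_{-\pi}^\pi I(\theta)\,d\theta=\frac1n\sum_k|\xi_k|_2^2\le338 .
$$
Therefore $\sum_{j=0}^JS_j<5\cdot10^4$. By (3.1), some $j$ has $S_j\le1/(4M^2)$.

*A quiet band gives a good level.* Fix such a $j$, and put $L=M^j$, $\ell=M^{j+1}$ and $L'=M^{j+2}$. Let $x_k=\sum_{l\le k}\xi_l$. Write $x^L_k=L^{-1}\sum_{l=0}^{L-1}x_{k-l}$, and define $\xi^L$ and $\xi^{L'}$ in the same way. Then $x^L_k-x^L_{k-1}=\xi^L_k$. With $\zeta=\xi^L-\xi^{L'}$, Parseval's identity yields
$$
\sum_k|\zeta_k|_2^2=nS_j\le\frac{N_j\ell}{4M^2}.
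$$
Block $b$ corresponds to the steps $b\ell<k\le(b+1)\ell$. At most $N_j/4$ blocks have $\sum|\zeta_k|_2^2>\ell/M^2$ over these steps. At most $N/4\le N_j/4$ blocks contain a long step. It suffices to show that every remaining block is flat.

For such a block, let $k_0=b\ell$ and $v=\xi^{L'}_{k_0}$. Since it has no long step, for $k_0\le k\le k_0+\ell$ we have
$$
y_k-y_{k_0}-(k-k_0)v=(x-x^L)_k-(x-x^L)_{k_0}+\sum_{l=k_0+1}^k\zeta_l+\sum_{l=k_0+1}^k(\xi^{L'}_l-v).
$$
Each of the first two terms has norm at most $13L$. By the Cauchy–Schwarz inequality, the third has norm at most $\ell/M=L$. Since $|\xi^{L'}_{l+1}-\xi^{L'}_l|\le26/L'$, the fourth has norm at most $26\ell^2/L'=26L$. The total is at most $53L$.

After division by $L$ and rounding, $y^{(j)}_{bM+k}$ is within $54$ of the affine function $y_{k_0}/L+kv$ for $0\le k\le M$. This applies to both endpoints, so the chord is also within $54$ of that function. The second condition in (3.2) follows. The first holds because $|z_{b+1}-z_b|\le13M+1$. $\square$

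### A.2 Proof of Proposition 4.1

We begin with the standard propagation bounds.

**Lemma A.1.** *Let $V,V'$ be dissipative, $s\ge0$, $D\ge0$ and $X,X'\subset\mathbb Z^2$. Then $\|e^{-isH_V}\|\le1$, and $e^{-isH_V}$ is entire in each $V_x$. Furthermore:*

*(i) If $\operatorname{dist}(X,X')\ge D$, then $\|\mathbf 1_{X'}e^{-isH_V}\mathbf 1_X\|\le e^{11s-D}$.*

*(ii) If $V=V'$ at all sites at distance less than $D$ from $X$, then $\|(e^{-isH_V}-e^{-isH_{V'}})\mathbf 1_X\|\le2e^{11s-D}$.*

*Proof.* The generator $-iH_V$ is a skew-adjoint operator plus the bounded nonpositive operator $\Im V$, so it generates contractions. The semigroup is entire in $V_x$ because a change of $V_x$ is a bounded perturbation.

In the Dyson series
$$
e^{-isH_V}=\sum_{k\ge0}(-i)^k\int_{\substack{s_0+\dots+s_k=s\\ s_0,\dots,s_k\ge0}}e^{-is_kV}\Delta\cdots\Delta e^{-is_0V}\,ds_1\cdots ds_k,
$$
the $k$th term has norm at most $(4s)^k/k!$. Applied to a function supported in $X$, it is supported within distance $k$ of $X$ and involves $V$ only there. Hence the terms with $k<D$ vanish in (i) and cancel in (ii). Finally,
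$$
\sum_{k\ge D}\frac{(4s)^k}{k!}\le e^{4es-D}\le e^{11s-D}.\qquad\square
$$

Two cells $Q_j(a)$ and $Q_j(a')$ are at distance at least $(|a-a'|-1)\tau_j$. Lemma A.1 therefore gives
$$
\|\chi_j(a')U_j^k\chi_j(a)\|\le\min\big\{1,\,e^{\tau_j(11k+1-|a-a'|)}\big\}. \tag{A.1}
$$

*Part (a).* To a trajectory $y$ attach the amplitude
$$
\alpha(y)=\langle\delta_0,\chi_0(y_n)U_0\chi_0(y_{n-1})\cdots U_0\chi_0(y_0)\delta_0\rangle .
$$
By (A.1) these amplitudes are absolutely summable. Since $\sum_a\chi_0(a)$ is the identity, their sum is $\langle\delta_0,e^{-itH_V}\delta_0\rangle$.

A trajectory with no good level has more than $N/4$ long steps, by Proposition 3.1. By (A.1), a long step $a$ contributes a factor at most $e^{-\tau}e^{13-|a|}$, and any other step a factor at most $1$. The sum of $|\alpha(y)|$ over these trajectories is thus at most
$$
e^{-\tau N/4}\Big(27^2+\sum_{|a|>13}e^{13-|a|}\Big)^n\le C_1^ne^{-\tau N/4}.
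$$

Every other trajectory has a unique triple $(j,z,\Phi)$. Conversely, fix $j$, $z\in\mathcal Z_j$ and $\Phi$ with $|\Phi|\ge N_j/2$. By (4.1), *every* trajectory with level-$j$ endpoints $z$ and set of flat blocks $\Phi$ has largest good level $j$. So the rule that selects $j$ imposes no further constraint inside the blocks.

The cell $Q_j(a)$ is the disjoint union of the cells $Q_0(a')$ with $\lfloor a'/M^j\rfloor=a$. Summing $\alpha(y)$ over all $y$ with a given level-$j$ skeleton therefore gives the analogous product built from $U_j$ and $\chi_j$. Now sum over the interior skeleton points of each block. The flat choices give $Y_b$, all choices give $\chi_j(z_{b+1})U_j^M\chi_j(z_b)$, and the nonflat choices give the difference. Hence the trajectories with triple $(j,z,\Phi)$ sum to $A_{j,z,\Phi}(V)$.

*Part (b).* Holomorphy follows from Lemma A.1. For dissipative $V$, the operator $Y_b$ is a contraction, so $\|B_b\|\le2$. If $|z_{b+1}-z_b|>108M$, then $Y_b=0$, and (A.1) with $k=M$ gives $\|B_b\|\le\omega(z_{b+1}-z_b)$. This proves $|A_{j,z,\Phi}|\le\Omega(z)$. After increasing $C_1$ if necessary, $\sum_a\omega(a)\le C_1M^2$, which gives the bound on $\sum_z\Omega(z)$.

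*Part (c).* For $b\in\Phi$ and $0\le k<M$, the support of $P_{b,k}$ is at distance at least $13\tau_j$ from the complement of $\mathcal T$. By Lemma A.1(ii),
$$
\|U_jP_{b,k}\|\le\|e^{-i\tau_jH_{V'}}\|+2e^{-2\tau}.
$$
Each $Y_b$ with $b\in\Phi$ either vanishes, or contains $M$ such factors and has $\omega(z_{b+1}-z_b)=2$. The other blocks are bounded as in (b). $\square$

### A.3 Proof of Theorem 5.1

The contribution of $\mathcal E^c$ is at most $\mathbb P(\mathcal E^c)$. On $\mathcal E$ we use Proposition 4.1(a). Its error term is at most $e^{-N}$, because $n=NM^{J+1}$ and $\tau\ge\tau_*$. Proposition 4.1(b) allows expectations to be taken term by term.

At level $j$ there are at most $2^{N_j}$ sets $\Phi$, each with $|\Phi|\ge N_j/2$. By (5.1), this level contributes at most
$$
2\big(2C_1M^2e^{-\kappa M/2}\big)^{N_j}\le2e^{-N_j}\le2e^{-N}.
$$
Summing over the $J+1$ levels completes the proof. $\square$

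### A.4 Proofs of Proposition 5.1 and Theorem 2.2

Put $\beta=\sigma^2/(2C_0)$, and choose $\tau_\sigma\ge1$ with $e^{-\beta}+2e^{-2\tau_\sigma}\le e^{-\beta/2}$. Fix $(j,z,\Phi)$, condition on the potential outside $\mathcal T$, and let $\eta=\beta/\tau_j$.

By Proposition 4.1(b), the contour of each $V_x$ with $x\in\mathcal T$ may be moved to $\mathbb R-i\eta$. The Gaussian density $p$ satisfies $|p(v-i\eta)|=p(v)e^{\eta^2/(2\sigma^2)}$. By (4.2), the total variation of the translated product measure is
$$
\exp\Big(\frac{\eta^2|\mathcal T|}{2\sigma^2}\Big)\le e^{\beta M|\Phi|/4}.
$$
The translated potential agrees on $\mathcal T$ with $V'=V-i\eta$, and $\|e^{-i\tau_jH_{V'}}\|=e^{-\beta}$. By Proposition 4.1(c), the integrand is at most $\Omega(z)e^{-\beta M|\Phi|/2}$. This proves (5.1) with $\kappa=\beta/4$, and hence Proposition 5.1.

For Theorem 2.2, take $M=M(\kappa)$ and $\bar\tau=\max(\tau_*,\tau_\sigma)$. Given $t\ge M^{J+1}\bar\tau$, put
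$$
N=\Big\lfloor \frac t{M^{J+1}\bar\tau}\Big\rfloor,\qquad \tau=\frac t{NM^{J+1}}\ge\bar\tau .
$$
Theorem 5.1 gives $|\gamma(t)|\le(2J+3)e^{-N}$, which is the required exponential bound. $\square$

### A.5 Proof of Proposition 5.2

For a scalar $\eta\ge0$, define the almost analytic extension
$$
q_\eta(v)=\sum_{l=0}^h\frac{(-i\eta)^l}{l!}q^{(l)}(v).
$$
It is supported in $[-\lambda,\lambda]$. Since $q\ge0$, Taylor's formula gives $(q')^2\le2\|q''\|_\infty q$, and hence $|q-i\eta q'|\le q+\eta^2\|q''\|_\infty$. Consequently
$$
\|q_\eta\|_1\le1+3\lambda\|q''\|_\infty\eta^2+O(\eta^3)\le e^{C_q\eta^2},\qquad 0\le\eta\le\eta_0, \tag{A.2}
$$
for a suitable $\eta_0>0$.

Let $f$ first be a function of one variable. Integration by parts gives
$$
\begin{aligned}
\frac d{d\eta}\int f(v-i\eta)q_\eta(v)\,dv&=\int f(v-i\eta)\,(i\partial_v+\partial_\eta)q_\eta(v)\,dv\\
&=\frac{i(-i\eta)^h}{h!}\int f(v-i\eta)\,q^{(h+1)}(v)\,dv .
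\end{aligned}
$$
It follows that
$$
\Big|\int f(v)q(v)\,dv-\int f(v-i\eta)q_\eta(v)\,dv\Big|\le CB\eta^{h+1}. \tag{A.3}
$$

In several variables, apply (A.3) to one coordinate at a time and integrate over the others. By (A.2), the error at coordinate $x$ is at most $CB\eta_x^{h+1}\exp(C_q\sum_y\eta_y^2)$. The integral that remains at the end is at most $B'\exp(C_q\sum_y\eta_y^2)$. $\square$

### A.6 Proof of Proposition 5.3

*A stationary estimate.* We claim that
$$
\|u\|^2\le\langle u,Wu\rangle+K^R\|(H_V-E)u\|^2,\qquad u\in\ell^2(\mathbb Z^2),\ E\in\mathbb R. \tag{A.4}
$$
For $|E|\ge\lambda+5$ this follows from $\|H_V\|\le\lambda+4$. Otherwise put $f=(H_V-E)u$. The equation at the site $x+e_1$ reads
$$
u(x)=f(x+e_1)+(E-V_{x+e_1})u(x+e_1)-u(x+2e_1)-u(x+e_1+e_2)-u(x+e_1-e_2).
$$
Therefore
$$
|u(x)|\le|f(x+e_1)|+(\Lambda-1)\max_{y\in x+\mathcal N}|u(y)| .
$$
If $x$ is inactive and $y\in x+\mathcal N$, then $|y-x|\le2$. Also $r(y)\le r(x)-1$, because $r(y)<R$ and $x$ can be prefixed to any chain from $y$. Induction on $r(x)$ now gives
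$$
|u(x)|\le\Lambda^{r(x)}\max_{|y-x|\le2r(x)}\max\{|f(y)|,\ \mathbf 1_{\mathcal A}(y)|u(y)|\}.
$$
Square this inequality, bound the maxima by sums, and sum over $x$. By (5.2),
$$
\|u\|^2\le\sum_yw_y\big(|f(y)|^2+\mathbf 1_{\mathcal A}(y)|u(y)|^2\big),
$$
which implies (A.4).

*Passage to the evolution.* Put $\eta=\beta/T$. Let $u(s)=e^{-is(H_V-i\eta W)}u_0$ with $\|u_0\|=1$, and set $\rho=\|u(T)\|^2$. Since $\frac d{ds}\|u\|^2=-2\eta\langle u,Wu\rangle$, we have $\rho\le\|u(s)\|^2\le1$ on $[0,T]$ and
$$
\int_0^T\langle u,Wu\rangle\,ds=\frac{(1-\rho)T}{2\beta}.
$$
Let $\varphi(s)=\sin(\pi s/T)$ on $[0,T]$ and $\varphi(s)=0$ elsewhere. Then
$$
(i\partial_s-H_V)(\varphi u)=i\varphi'u-i\eta\varphi Wu .
$$
Apply (A.4) to the vector $\int e^{iEs}\varphi(s)u(s)\,ds$ and integrate over $E$. Plancherel's theorem gives
$$
\int\varphi^2\|u\|^2\,ds\le\int\varphi^2\langle u,Wu\rangle\,ds+K^R\int\|\varphi'u-\eta\varphi Wu\|^2\,ds .
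$$
The left side is at least $\rho T/2$. The last term is at most
$$
\frac{K^R(\pi+K^R)^2}T\le\frac{18K^{3R}}T\le\frac T8 .
$$
Thus $\beta\rho\le1-\rho+\beta/4$, and so
$$
\rho\le\frac{1+\beta/4}{1+\beta}\le1-\frac{3\beta}8\le e^{-3\beta/8}.\qquad\square
$$

### A.7 Proof of Theorem 2.1

*Choice of constants.* Fix $m\ge1$ and define $\delta$ by $4\delta=K^{-4(m+2)}$. Let $p$ be the density of $\mu$. Let $p_k$ be the step function equal to the infimum of $p$ on each dyadic interval of length $2^{-k}$. By **A.2**, $p_k$ increases to $p$ almost everywhere, so $\int p_k\to1$.

Take $k$ large and smooth the finitely many steps of $p_k$ from below. After normalization, this gives a $C^\infty$ probability density $q$, supported in $[-\lambda,\lambda]$, with $(1-\delta)q\le p$. Thus
$$
p=(1-\delta)q+\delta\tilde q
$$
for a probability density $\tilde q$ on $[-\lambda,\lambda]$. Now set, in this order,
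$$
\beta=\min\Big\{1,\frac1{128\,C_qC_0}\Big\},\qquad \kappa=\frac\beta{16},\qquad M=M(\kappa),\qquad h=4mM^{J+1}+4 .
$$
None of these quantities depends on $t$. For large $t$, put
$$
N=\lceil m\log t\rceil,\qquad \tau=\frac t{NM^{J+1}},\qquad R=\Big\lfloor\frac{\log t}{4\log K}\Big\rfloor .
$$
Then $\tau$ is of order $t/\log t$, and $t^{1/4}/K\le K^R\le t^{1/4}$. In particular, $\tau\ge\max\{\tau_*,12K^{3R/2}\}$ for large $t$.

*The active set.* Declare each site with $|x|\le12t$ inactive independently with probability $\delta$, and declare all other sites active. Given $\mathcal A$, draw the $V_x$ independently, from $q$ at active sites and from $\tilde q$ at inactive sites.

This potential has the original law on $\{|x|\le12t\}$. By Lemma A.1(ii), its averaged return amplitude differs from $\gamma(t)$ by at most $2e^{-t}$. We work with it for the rest of the proof.

The sites of a chain are distinct, so $\mathbb P(r(x)\ge r)\le(4\delta)^r$. The event $\mathcal E=\{r(x)<R\text{ for all }x\}$ depends only on $\mathcal A$ and satisfies
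$$
\mathbb P(\mathcal E^c)\le(24t+1)^2(4\delta)^R=O(t^{-m}). \tag{A.5}
$$
Minkowski's inequality applied to (5.2) gives
$$
(\mathbb EW_y^2)^{1/2}\le\sum_{r\ge0}(4r+1)^2\Lambda^{2r}(4\delta)^{r/2}\le\sum_{r\ge0}\big(K\sqrt{4\delta}\big)^r\le2. \tag{A.6}
$$

*Translation on the active part of the tube.* Fix $(j,z,\Phi)$. Put $X=\mathcal T\cap\mathcal A$ and $\eta_x=\beta W_x/\tau_j$. For large $t$ we have $\eta_x\le t^{-1/2}$ at every site. Condition on an active set for which $\mathcal E$ holds, and on the potential outside $X$. The remaining variables are iid with density $q$.

The potential $V-i\eta\mathbf 1_X$ agrees on $\mathcal T$ with $V'=V-i\beta\tau_j^{-1}W$. For large $t$ we have $e^{-3\beta/16}+2e^{-2\tau}\le e^{-\beta/8}$. By Propositions 4.1 and 5.3, the hypotheses of Proposition 5.2 therefore hold for $f=A_{j,z,\Phi}$, with
$$
B=\Omega(z),\qquad B'=\Omega(z)e^{-\beta M|\Phi|/8}.
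$$

Since $M|\Phi|\le n\le2mM^{J+1}\log t$, we have $B'\ge Bt^{-2mM^{J+1}}$. Also $|X|\le C_0t^2$, by (4.2) and $MN_j\tau_j=t$. The choice of $h$ then gives
$$
CB\sum_{x\in X}\eta_x^{h+1}\le CC_0Bt^{2-(h+1)/2}\le B'
$$
for large $t$, uniformly in $(j,z,\Phi)$. Proposition 5.2 yields
$$
\big|\mathbb E[\mathbf 1_{\mathcal E}A_{j,z,\Phi}(V)]\big|\le2\,\Omega(z)e^{-\beta M|\Phi|/8}\;\mathbb E\exp\Big(C_q\sum_{x\in\mathcal T}\eta_x^2\Big). \tag{A.7}
$$

*The cost of the translation.* The variable $W_x$ depends only on the part of $\mathcal A$ within distance $4R$ of $x$. Split $\mathbb Z^2$ into its $\nu=(8R+1)^2$ residue classes modulo $8R+1$. Within each class the $\eta_x$ are independent.

For large $t$ we have $\nu C_q\eta_x^2\le1$. Hölder's inequality over the classes and the bound $e^u\le1+2u$ on $[0,1]$ give
$$
\mathbb E\exp\Big(C_q\sum_{x\in\mathcal T}\eta_x^2\Big)\le\prod_{x\in\mathcal T}\big(\mathbb Ee^{\nu C_q\eta_x^2}\big)^{1/\nu}\le\exp\Big(2C_q\sum_{x\in\mathcal T}\mathbb E\eta_x^2\Big).
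$$
By (A.6), (4.2) and the choice of $\beta$, the last exponent is at most
$$
8C_qC_0\beta^2M|\Phi|\le\beta M|\Phi|/16 .
$$
Together with (A.7), this proves (5.1) with $\kappa=\beta/16$.

*Completion of the argument.* Theorem 5.1 and (A.5) show that, for all sufficiently large $t$,
$$
|\gamma(t)|\le(2J+3)e^{-N}+\mathbb P(\mathcal E^c)+2e^{-t}=O(t^{-m}).
$$
Since $m$ was arbitrary, the theorem follows. $\square$
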